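\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,enumerate}
\newcommand{\scri}{\mathcal{I}}
\newcommand{\hor}{\mathcal{H}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\reals}{\mathbb{R}}
\newcommand{\sphere}{\mathbb{S}}
\newcommand{\sU}{\mathsf{U}}
\newcommand{\sV}{\mathsf{V}}
\newcommand{\sT}{\mathsf{T}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\dist}{\operatorname{dist}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\title[Price's law for charged Dirac fields]{Price's law for charged massless Dirac fields on all Kerr--Newman black holes}
\author{Claude}
\date{Autonomous unpublished manuscript}

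\begin{document}

\begin{abstract}
We prove Price's law for the charged massless Dirac equation outside every Kerr--Newman black hole, extremal ones included. The charge is arbitrary and the solution has no symmetry. We obtain pointwise decay in the whole exterior, with sharp rates on compact sets, on null infinity and on the event horizon, and we compute the leading terms. At extremality every azimuthal mode generates its own oscillating Dirac--Coulomb tail, and we show that these tails can be summed. On extremal Kerr the field decays exactly like $t^{-1}$ on compact sets, while its supremum near the horizon generically does not decay.
\end{abstract}

\maketitle

\section{Introduction}

We study the late-time behavior of a charged massless Dirac field outside a charged rotating black hole. In Minkowski space with a Coulomb potential $Z/r$, $0<|Z|<\frac12$, Baskin, Gell-Redman and Marzuola~\cite{BGM} found two decay rates: $t^{-1-2\sqrt{1-Z^2}}$ at a fixed point of space, and $t^{-2-\sqrt{1-Z^2}}$ along timelike rays of nonzero velocity. We treat the black hole problem of which theirs is a model, for all $Z$ and all black hole parameters.

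Let $M>0$ and $a^2+Q^2\le M^2$, and put
\[
d=\sqrt{M^2-a^2-Q^2},\qquad \Delta=(r-M)^2-d^2,\qquad r_+=M+d.
\]
The black hole is \emph{extremal} if $d=0$. Let $Z=-eQ$, where $e$ is the charge of the field. Multiply the spinor, written in the symmetric frame, by $\Delta^{1/4}(r\mp ia\cos\theta)^{1/2}$. The massless Dirac equation in $r>r_+$ then splits into the system
\begin{equation}\label{eq:dirac}
\Big[\mathsf N\partial_t+a\partial_\varphi+iZr+\sigma_3\Delta\partial_r
+\sqrt\Delta\Big(\sigma_1\big(\partial_\theta+\tfrac12\cot\theta\big)+\frac{\sigma_2}{\sin\theta}\partial_\varphi\Big)\Big]\psi=0
\end{equation}
and its image under $\theta\mapsto\pi-\theta$; see \cite[Section 2]{FKSY}. Here the $\sigma_j$ are the Pauli matrices, $\mathsf N=r^2+a^2+a\sqrt\Delta\sin\theta\,\sigma_2>0$, and $\psi=(\psi_1,\psi_2)$ is a spinor on $\sphere^2$ depending on $(t,r)$. For large $r$ the physical field has size $|\psi|/r$. The evolution preserves
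\[
\langle\psi,\phi\rangle=\int\overline\phi\cdot\mathsf N\psi\;\Delta^{-1}\,dr\,d\Omega .
\]
Throughout, the initial value $\psi_0=\psi|_{t=0}$ is smooth and compactly supported in $(r_+,\infty)\times\sphere^2$.

Let $r_*,\varphi_*,\vartheta_*$ be the primitives of $(r^2+a^2)/\Delta$, $a/\Delta$, $r/\Delta$ that vanish at $r=3M$, and set
\[
\tau=t-|r_*|,\qquad\rho_\scri=1+\max(r_*,0),\qquad\rho_\hor=1+\max(-r_*,0).
\]
Thus $\tau$ is retarded time near null infinity $\scri$ and advanced time near the event horizon $\hor$. The radiation fields $\psi_\scri$ and $\psi_\hor$ are the limits of $e^{\pm iZ\vartheta_*}\psi$ as $r_*\to\pm\infty$ with $(\tau,\theta,\varphi\mp\varphi_*)$ fixed. We measure decay by
\[
w_\gamma(\tau,\rho)=\tau^{-1-\gamma}\Big(\frac{\rho}{\tau+\rho}\Big)^{\gamma}\quad(\gamma>0),\qquad
w_0(\tau,\rho)=\tau^{-1}\log\big(2+\min(\rho,\tau/\rho)\big).
\]

At time frequency $\omega$, the angular operator \eqref{eq:A} has positive eigenvalues $\lambda_{m\kappa}(\omega)$, where $m\in\mathbb Z+\frac12$, $\kappa\ge|m|+\frac12$ is an integer, and $\lambda_{m\kappa}(0)=\kappa$. The \emph{thresholds} of the azimuthal number $m$ are the frequency $0$ and, in the extremal case only,
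\[
\omega_m=\frac{am+ZM}{M^2+a^2}.
\]
A \emph{channel} is a triple $c=(m,\kappa,\omega_c)$ in which $\omega_c$ is a threshold. We call $\scri$ a \emph{long end} of $c$ if $\omega_c=0$, and we call $\hor$ a long end if $d=0$ and $\omega_c=\omega_m$. An end that is not long is \emph{short}. Put
\[
\lambda_c=\lambda_{m\kappa}(\omega_c),\qquad\beta_c=2M\omega_c-Z,\qquad\nu_c=\sqrt{\lambda_c^2-\beta_c^2},
\]
with the root chosen so that either $\nu_c\ge0$ or $\beta_c\Im\nu_c<0$. Finally, let
\[
\gamma_\scri=\Re\sqrt{1-Z^2},\qquad\gamma_\hor=\inf\{\Re\nu_c:\hor\text{ is a long end of }c\}.
\]
If $d>0$, then $\gamma_\hor=+\infty$ and we set $w_{\gamma_\hor}=0$.

Our main result is the following.

\begin{theorem}\label{thm:main}
For all $a^2+Q^2\le M^2$ and $Z\in\reals$, the solution of \eqref{eq:dirac} satisfies
\begin{equation}\label{eq:main}
|\psi|\lesssim w_{\gamma_\scri}(\tau,\rho_\scri)+w_{\gamma_\hor}(\tau,\rho_\hor),\qquad\tau\ge1,\quad r>r_+.
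\end{equation}
The radiation fields exist, and for $r_+<r_1<r_2$,
\begin{equation}\label{eq:rates}
\begin{gathered}
\sup_{r_1\le r\le r_2}|\psi|\lesssim\tau^{-1-2\min(\gamma_\scri,\gamma_\hor)},\\
|\psi_\scri|\lesssim\tau^{-1-\min(\gamma_\scri,2\gamma_\hor)},\qquad
|\psi_\hor|\lesssim\tau^{-1-\min(2\gamma_\scri,\gamma_\hor)}.
\end{gathered}
\end{equation}
If $Z\ne0$, none of these three exponents can be improved for generic data. If $Z=0$, $d=0$ and $a\neq0$, the same is true of the first and third.

In the extremal case, $\gamma_\hor<1$ unless $a=Z=0$, and $\gamma_\hor=0$ if $|a|>M/2$.
\end{theorem}

Here \emph{generic} means outside a countable union of closed hyperplanes. Theorem~\ref{thm:main} follows from a description of each channel. Let $\rho_c$ be the largest of the functions $\rho_\scri,\rho_\hor$ that belong to the long ends of $c$. Writing $\nu=\nu_c$ and $\beta=\beta_c$, define
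\[
\sT(\tau,\rho)=\tau^{-\nu-i\beta}(\tau+2\rho)^{-\nu+i\beta}
\begin{pmatrix}\tau^{-1}&0\\0&(\tau+2\rho)^{-1}\end{pmatrix}
\]
for the long end $\scri$. For the long end $\hor$, interchange the diagonal entries.

\begin{theorem}\label{thm:tails}
For $\tau\geq1$ there is a decomposition $\psi=\sum_c\psi_c+O(\tau^{-\infty})$, uniform in $r>r_+$, such that for every $\gamma\ge0$ and every $N$,
\begin{equation}\label{eq:channelbound}
|\psi_c|\le C_{N,\gamma}\,\kappa^{-N}w_\gamma(\tau,\rho_c)\quad\text{for all $c$ with }\Re\nu_c\ge\gamma .
\end{equation}
If $c$ has one long end, the following hold as $\tau\to\infty$.
\begin{enumerate}[(i)]
\item If $\nu>0$, then $e^{i\omega_ct}\psi_c=b_c\sT(\tau,\rho_c)\phi_c+o(w_\nu(\tau,\rho_c))$, uniformly in $r>r_+$.
\item If $\nu^2<0$, then $e^{i\omega_ct}\psi_c=b_c\tau^{-1-2\nu}P_c(\log\tau)\phi_c+o(\tau^{-1})$ where $\rho_c$ is bounded. The function $P_c$, given by \eqref{eq:P}, has period $\pi/|\nu|$ and mean one.
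\item If $\nu=0$, then $e^{i\omega_ct}\psi_c=\tau^{-1}(\log\tau)^{-2}(b_c\phi_c+o(1))$ where $\rho_c$ is bounded.
\end{enumerate}
Here $e^{-i\omega_ct}\phi_c$ and $e^{-i\omega_ct}\phi_c^*$ are the nonzero separated solutions defined in \eqref{eq:phi}, and
\[
b_c=\pm K_c\langle\psi_0,\phi_c^*\rangle,\qquad
K_c=\frac{4^\nu\,\Gamma(\nu-i\beta)}{\lambda_c\,\Gamma(1+2\nu)\,\Gamma(-\nu-i\beta)},
\]
with the sign $+$ for $\scri$ and $-$ for $\hor$. If $c$ has two long ends, then $\nu>0$ and (i) holds with a sum of two such terms, one for each end.
\end{theorem}

Proposition~\ref{prop:lead} also gives the leading terms in cases (ii) and (iii) in the region $\rho_c\gtrsim\tau$.

If $d>0$ and $0<|Z|<1$, the two channels with $\kappa=1$ dominate. Part (i) then gives one formula valid from the horizon to null infinity, and it contains both rates of \cite{BGM}. At extremality the horizon acts as a second Coulomb end, whose effective charge $\beta_c$ grows with $m$ when $a\ne0$. If $|a|>M/2$, infinitely many channels fall under (ii), even when $Z=0$. By \eqref{eq:channelbound} and dominated convergence, the sum of their leading terms equals $\psi$ up to $o(t^{-1})$ on compact sets.

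The tails also produce an instability of the type found by Aretakis~\cite{Ar}. Up to a smooth nonvanishing factor, $\eta=\Delta^{-1/2}e^{-iZ\vartheta_*}\psi_1$ is a component of the field in a frame and gauge that are regular at $\hor$. We view it in the regular coordinates $(\tau,r,\theta,\varphi+\varphi_*)$.

\begin{corollary}\label{cor:inst}
Let $d=0$ and $(a,Z)\ne(0,0)$. For generic data, every $j\ge0$ and every $\epsilon>0$,
\[
\limsup_{\tau\to\infty}\ \tau^{\gamma_\hor-j+\epsilon}\sup_{(M,2M)\times\sphere^2}|\partial_r^j\eta|>0 .
\]
In particular $\partial_r\eta$ is unbounded. If $|a|>M/2$ we may take $\epsilon=0$, so $\eta$ itself does not decay uniformly near the horizon.
\end{corollary}

\begin{remark}
The constant $K_c$ vanishes exactly when $\beta=0$ and $\nu$ is a positive integer. This is the cancellation caused by Huygens' principle. When $Z=0$ it removes the leading contribution of $\scri$, and we do not compute the next one. Our constants are not claimed to be uniform as $d\to0$.
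\end{remark}

The study of tails goes back to Price~\cite{Pr}. For neutral scalar waves on subextremal Kerr we refer to Tataru~\cite{Ta}, Hintz~\cite{Hi1} and Angelopoulos--Aretakis--Gajic~\cite{AAG2}. For neutral Dirac fields, Price's law was proved by Ma--Zhang~\cite{MZ} on Schwarzschild and by Millet~\cite{Mi} on subextremal Kerr. Scaling-critical potentials are treated in \cite{BBG,BGM,Ga1,GV,Hi2}. For the charged Dirac equation with mass on subextremal Kerr--Newman, Finster--Kamran--Smoller--Yau~\cite{FKSY} proved local decay for general data, without a rate.

The closest result to ours is that of Gajic~\cite{Ga3}, which confirms predictions of Hod--Piran~\cite{HP}. It gives the tails and instabilities of charged \emph{scalar} fields on Reissner--Nordstr\"om. It is unconditional at and near extremality and for small charge, and otherwise assumes mode stability. The alternative (i)--(iii) and the product form of the profile in (i) have scalar counterparts there.

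For neutral scalar waves on extremal backgrounds, tails were obtained in \cite{AAG1} when $a=0$. On extremal Kerr, Gajic~\cite{Ga2} treated individual azimuthal modes under an integrability assumption. Fang--Giorgi--Wan~\cite{FGW} proved decay and horizon instability without symmetry on strongly charged extremal Kerr--Newman. The exponents at $\omega_m$, and the idea that a self-similar near-horizon solution governs the tail, come from the mode calculations of Casals--Gralla--Zimmerman~\cite{CGZ} and Gralla--Zimmerman~\cite{GZ}. We know of no earlier proof of Price's law for a charged Dirac field on a black hole.

To sum over channels, we need estimates that lose only a power of the frequency, even though $\nu_c^2$ may be large of either sign or close to zero. These come from an elementary property of the radial system: the length of a solution is convex in the classically forbidden region, and its derivative is controlled by the flux in the allowed region. Section~\ref{sec:green} derives the resulting bounds for the Green's function. Section~\ref{sec:asymp} proves the theorems and the corollary. Appendix~\ref{app:ang} contains the angular estimates, and Appendix~\ref{app:model} solves the model problem.

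\section{Separation of variables and the Green's function}\label{sec:green}

We use the separation of Chandrasekhar and Page~\cite{Ch,Pa}. Put $y=r-M$ and $x=e^s=(y+\sqrt\Delta)/2$, so that
\[
ds=dr/\sqrt\Delta,\qquad y=x+d^2/4x,\qquad\sqrt\Delta=x-d^2/4x.
\]
For dependence $e^{-i\omega t+im\varphi}$, equation \eqref{eq:dirac} becomes $\partial_s\psi=(ip\sigma_3+A(\omega))\psi$, where
\begin{equation}\label{eq:A}
A(\omega)=\begin{pmatrix}0&-\partial_\theta-\frac12\cot\theta-q\\ \partial_\theta+\frac12\cot\theta-q&0\end{pmatrix},\qquad q=\frac m{\sin\theta}-a\omega\sin\theta,
\end{equation}
and
\begin{equation}\label{eq:p}
p=\omega\sqrt\Delta+\frac{\beta y+k}{\sqrt\Delta},\qquad\beta=2M\omega-Z,\qquad k=(2M^2-Q^2)\omega-am-ZM .
\end{equation}
When $d=0$ we have $p=\omega x+\beta+k/x$ and $k=(M^2+a^2)(\omega-\omega_m)$.

Let $\Lambda=\max(|\omega|,C_*\kappa)$, where $C_*\ge2$ is such that $|\omega_c|+1\le C_*\kappa$ for all channels. Thus $\Lambda$ does not depend on $\omega$ near a threshold. We write
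\[
f\preceq g\quad\text{if}\quad f\le C\Lambda^Cg,
\]
with $C$ independent of $m,\kappa,\omega$ and of the spacetime point. Constants may depend on $M,a,Q,Z$, on $\gamma$, on the support of the data and on the number of derivatives taken.

\begin{lemma}\label{lem:ang}
For fixed $m$ and real $\omega$, the eigenvalues $\pm\lambda_{m\kappa}(\omega)$ of $A(\omega)$ are simple and nonzero, and $|\lambda_{m\kappa}-\kappa|\le|a\omega|$. There are real eigenfunctions $S=(S_1,S_2)$ for $\lambda=\lambda_{m\kappa}$ such that each of the families $\{e^{im\varphi}S_1\}$ and $\{e^{im\varphi}S_2\}$ is an orthonormal basis of $L^2(\sphere^2)$. Both $\lambda$ and $S$ extend holomorphically to a disc of radius $\Lambda^{-C}$ about each real frequency, and there $|\lambda|+\sup|S|\preceq1$.
\end{lemma}

The proof is in Appendix~\ref{app:ang}. The ansatz $(X_1S_1,X_2S_2)$ gives the radial equation
\begin{equation}\label{eq:ode}
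X'=B(s,\omega)X,\qquad B=ip\sigma_3+\lambda\sigma_1,\qquad{}'=\partial_s .
\end{equation}
For real $\omega$ it conserves the flux $J(X)=|X_1|^2-|X_2|^2$. When $d=0$, the reflection
\begin{equation}\label{eq:refl}
X(s)\mapsto(X_2(-s),-X_1(-s))
\end{equation}
interchanges the two ends and the roles of $\omega$ and $k$.

\subsection{The outgoing solutions}
Fix a compact interval $\K$ of values of $s$ that contains the support of $\psi(t)$ for $0\le t\le1$ and the point $r=3M$. Fix $\delta\in(0,1)$ so that $|\omega_m|\ge4\delta$ whenever $\omega_m\ne0$. For real $\omega$ other than a threshold, define $I=I(\omega)=[s_-,s_+]$ by
\[
e^{s_+}=\frac{\Lambda^{C_0}}{\varepsilon_+},\qquad
e^{s_-}=\Lambda^{-C_0}\varepsilon_-\ \ (d=0),\qquad s_-=\log\frac d2+\Lambda^{-C_0}\ \ (d>0).
\]
Here $\varepsilon_+=\min(\delta,|\omega|)$, while $\varepsilon_-=\min(\delta,|\omega-\omega_m|)$ if $d=0$ and $\varepsilon_-=\delta$ if $d>0$. The constant $C_0$ is large; in particular $\K\subset I$. Let $\Phi=\omega r_*-m\varphi_*-Z\vartheta_*$, so that $\Phi'=p$.

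\begin{lemma}\label{lem:jost}
Let $\omega_0$ be real, and evaluate $s_\pm,\varepsilon_\pm,\Lambda$ at $\omega_0$. If $\varepsilon_+>0$, there is a solution $U=e^{i\Phi}\sU$ of \eqref{eq:ode}, holomorphic in $|\omega-\omega_0|\le\Lambda^{-C}\varepsilon_+$, such that $|\sU-(1,0)|\le\frac12$ for $s\ge s_+$ and $\sU\to(1,0)$ at $\scri$.

If $\varepsilon_->0$, there is a solution $V=e^{-i\Phi}\sV$, holomorphic in $|\omega-\omega_0|\le\Lambda^{-C}\varepsilon_-$, such that $|\sV-(0,1)|\le\frac12$ and $|\sV_1|\preceq\sqrt\Delta/\varepsilon_-$ for $s\le s_-$, and $\sV\to(0,1)$ at $\hor$.
\end{lemma}

\begin{proof}
In the quadrant $\Re x\ge e^{s_+}$, $\omega_0\Im x\ge0$, we solve
\begin{equation}\label{eq:volt}
\sU_1(x)=1-\lambda\int_x^\infty\sU_2\frac{dx'}{x'},\qquad
\sU_2(x)=-\lambda\int_x^\infty e^{2i(\Phi(x')-\Phi(x))}\sU_1\frac{dx'}{x'},
\end{equation}
integrating along $x+i\omega_0\reals_+$. There $\partial_x\Phi=\omega+O(\Lambda/|x|)$ is within $|\omega_0|/2$ of $\omega_0$, so the exponential is at most $e^{-|\omega_0||x'-x|}$. The second integral is thus at most $|\lambda|\sup|\sU_1|/|\omega_0x|$. Substitution in the first gives a contraction of norm $O(\Lambda^2/|\omega_0x|)$. This constructs $U$, and \eqref{eq:refl} gives $V$ when $d=0$.

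If $d>0$, let $s_0=\log(d/2)$ and solve
\[
\sV_2(s)=1+\lambda\int_{s_0}^s\sV_1\,ds',\qquad\sV_1(s)=\lambda\int_{s_0}^se^{2i(\Phi(s)-\Phi(s'))}\sV_2\,ds'.
\]
Since $dr_*/ds\le C/(s-s_0)$, the exponential is at most $((s-s_0)/(s'-s_0))^{1/2}$ when $\Im\omega$ is small. Iteration converges for $s\le s_-$ and gives $|\sV_1|\lesssim|\lambda|(s-s_0)\lesssim|\lambda|\sqrt\Delta$.
\end{proof}

For real $\omega$ we have $J(U)=1$ and $J(V)=-1$. Hence the Wronskian $W=\det(U,V)$ satisfies $|W|\ge|U_1V_2|-|U_2V_1|\ge1$. The Green's function of $\partial_s-B$ is given, for $f\in\mathbb C^2$, by
\begin{equation}\label{eq:G}
G(s,s')f=\frac1W\begin{cases}U(s)\det(f,V(s')),&s>s',\\ V(s)\det(f,U(s')),&s<s'.\end{cases}
\end{equation}

\subsection{Estimates at real frequencies}
Put $D(s)=1+\dist(s,\partial I)$ and $B_c=i\beta_c\sigma_3+\lambda_c\sigma_1$, so that $B_c^2=\nu_c^2$. Near a threshold we write $\xi=\omega-\omega_c$. By \eqref{eq:p}, $|p|\preceq1$ on $I$, and
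\begin{equation}\label{eq:throat}
|B(s,\omega)-B_c|\preceq e^{-D(s)},\qquad s\in I,\quad0<|\xi|\le\delta .
\end{equation}
If $c$ has two long ends, then $\omega_m=0$ and $|Z|=|am|/M\le|m|$. In that case
\begin{equation}\label{eq:two}
\nu_c^2=\kappa^2-Z^2\ge\tfrac34 .
\end{equation}

\begin{proposition}\label{prop:green}
For real $\omega$ other than a threshold, and $s,s'\in I$,
\begin{equation}\label{eq:G1}
|G(s,s')|\preceq D(s)D(s').
\end{equation}
If $0<|\xi|\le\delta$ and $\nu_c\ge\gamma>0$, then
\begin{equation}\label{eq:G2}
|G(s,s')|\preceq e^{-\gamma|s-s'|}.
\end{equation}
\end{proposition}

\begin{proof}
\emph{Step 1: we may assume that $|p|$ has no interior local maximum exceeding $\lambda$.} We compute
\[
\partial_yp=y\Delta^{-3/2}\big(\omega\Delta-k-\beta d^2/y\big).
\]
At a critical point, $p=(2\omega y+\beta)\sqrt\Delta/y$, and $\partial_y^2p$ has the sign of $2\omega y+\beta d^2/y^2$. At a local maximum of $|p|$ exceeding $\lambda$, we therefore have $\omega\beta<0$ and
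\begin{equation}\label{eq:hump}
\lambda<|p|=(|\beta|-2|\omega|y)\sqrt\Delta/y,\qquad k=\omega\Delta-\beta d^2/y .
\end{equation}
Then $|\omega|<|Z|/2M$ and $\lambda<|Z|$, so only finitely many pairs $(m,\kappa)$ are involved. Fix one. While $\omega$ stays away from the thresholds, $I$ has bounded length and both estimates follow from $|W|\ge1$. Near a threshold with $\nu_c^2<0$, the group $e^{sB_c}$ is bounded. By \eqref{eq:throat} and Gronwall's inequality, $U$ and $V$ are bounded on $I$, which gives \eqref{eq:G1}.

Near a threshold with $\nu_c^2\ge0$, \eqref{eq:hump} is impossible. This is clear if $\nu_c>0$. If $\nu_c=0$, then \eqref{eq:hump} forces $\omega y=O(\xi)$ and $1-\sqrt\Delta/y=O(\xi)$. Suppose that this happens for a sequence $\xi\to0$. If $\omega_c=0$, then $y$ is bounded, so $d=0$ and $k=\omega y^2\to0$. Thus $c$ has two long ends, contrary to \eqref{eq:two}. If $\omega_c\ne0$, then $d=0$ and $(M^2+a^2)\xi=k=\omega y^2=O(\xi^2)$, which is absurd.

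We may therefore split $I$ into three consecutive intervals, any of which may be absent. On the first, $|p|\ge\lambda$ and $|p|$ is nonincreasing. On the second, $|p|\le\lambda$. On the third, $|p|\ge\lambda$ and $|p|$ is nondecreasing.

\emph{Step 2: proof of \eqref{eq:G1}.} Let $X=G(\cdot,s')f$ with $|f|=1$. Put $n=|X|$ and $2X_1\overline X_2=R_1+iR_2$. On each side of $s'$, $X$ is either nowhere zero or identically zero. The equation gives
\[
nn'=\lambda R_1,\qquad R_2'=2pR_1,\qquad X''=(\lambda^2-p^2)X+ip'\sigma_3X.
\]
The last identity implies the Kato-type inequality
\begin{equation}\label{eq:kato}
n''\ge(\lambda^2-p^2)n,\qquad s\ne s'.
\end{equation}
The flux equals $j_+^2$ to the right of $s'$ and $-j_-^2$ to the left, for some $j_\pm\ge0$. Put $L=1+j_++j_-$. Since $X$ jumps by $f$ at $s'$, and by Lemma~\ref{lem:jost},
\begin{equation}\label{eq:flux}
L^2\lesssim1+n(s'-),\qquad n(s_\pm)\lesssim j_\pm .
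\end{equation}

On the first and third intervals we use a monotone current, in the spirit of \cite{DRS}. The quantity $E=|p|n^2-\lambda\sgn(p)R_2$ satisfies
\[
E'=|p|'n^2,\qquad(n')^2\le2\lambda^2(n^2-|R_2|)\le2\lambda E .
\]
So $E$ increases towards the endpoints of $I$. Also $\sqrt E$ is a seminorm of $X$, so it jumps by at most $\sqrt{2|p|}$ at $s'$. Hence $|n'|\preceq L$ on these two intervals. The same bound holds at $s_\pm$, because $|n'|\le\lambda n$.

On the second interval, \eqref{eq:kato} shows that $n'$ is nondecreasing, apart from a possible jump at $s'$. This jump is $O(\lambda)$, since $R_1/n$ is a Lipschitz function of $X$. We conclude that
\begin{equation}\label{eq:lip}
|n'|\preceq L\quad\text{on }I\setminus\{s'\}.
\end{equation}
Integrating from the nearer endpoint gives $n(s)\preceq LD(s)$. Now \eqref{eq:flux} gives $L\preceq D(s')$, and \eqref{eq:G1} follows.

\emph{Step 3: proof of \eqref{eq:G2}.} Fix $\epsilon>0$ small in terms of $\gamma$. By \eqref{eq:throat}, removing a length $C\log\Lambda$ from each end of $I$ leaves an interval $T=[t_-,t_+]$ on which
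\[
\lambda^2-p^2\ge\Omega(s):=\gamma^2-\epsilon(e^{t_--s}+e^{s-t_+})\ge\gamma^2/2.
\]
We may assume $|T|\ge1$, since otherwise \eqref{eq:G1} suffices. By \eqref{eq:kato} and \eqref{eq:lip}, $\int_Tn\preceq L$, and so $\sup_In\preceq L$. Then \eqref{eq:flux} gives $\sup_In\preceq1$.

By symmetry we consider $s>s'$. Let $s_1=\max(s',t_-)$ and $l=C'\log\Lambda$, with $C'$ large. If $t_+-s_1\le l$, there is nothing more to prove. Otherwise, note that $u''=\Omega u$ has solutions on $T$ comparable to $e^{\pm\gamma s}$, because $\int_T|\Omega-\gamma^2|\le2\epsilon$. The maximum principle gives
\begin{equation}\label{eq:max}
n(s)\lesssim n(s_1+)e^{-\gamma(s-s_1)}+n(t_+)e^{-\gamma(t_+-s)},\qquad s_1<s\le t_+ .
\end{equation}
There is no jump to the right of $s_1$, and $s_1$ lies in the second interval. So the argument of Step 2 gives the one-sided bound $n'\le\Lambda^Cj_+$ there. Since $j_+\le n$, it follows that $n(t_+)\le(1+\Lambda^Cl)\,n(t_+-l)$. Apply \eqref{eq:max} at $t_+-l$ and absorb its last term. This gives $n(t_+)\preceq e^{-\gamma(t_+-s_1)}$. Now \eqref{eq:max} proves the claim up to $t_+$, and the bound on $n'$ extends it to $s_+$.
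\end{proof}

\subsection{Dependence on the frequency}
Let $G_0$ be a Green's function of the form \eqref{eq:G} for an operator $\partial_s-B_0$. Extending a function $X$ on $[s_1,s_2]$ by zero, we obtain
\begin{equation}\label{eq:greenid}
X(s)=\int_{s_1}^{s_2}G_0(s,s'')\,(X'-B_0X)(s'')\,ds''+G_0(s,s_1)X(s_1)-G_0(s,s_2)X(s_2).
\end{equation}
The matrix $G_0(s,s_1)$ annihilates $V(s_1)$, and $G_0(s,s_2)$ annihilates $U(s_2)$.

This gives a perturbation principle. Take $G_0$ at a real frequency $\omega_0$, and let $[s_1,s_2]\subset I(\omega_0)$. Consider $X'-B(s,\omega)X=f\delta_{s'}$ on $[s_1,s_2]$ for complex $\omega$. At $s_2$ impose either the \emph{frozen} condition $X\parallel U(s_2,\omega_0)$ or, if $s_2=s_+$, the \emph{true} condition $X\parallel\sU(s_+,\omega)$. Do likewise at $s_1$. By \eqref{eq:greenid},
\[
X(s)=G_0(s,s')f+\int G_0(s,s'')\,d\mu(s'')\,X(s'').
\]
Here $\mu$ is $(B(s,\omega)-B(s,\omega_0))\,ds$ plus a point mass at each true endpoint $s_\pm$. By Lemma~\ref{lem:jost} and Cauchy's estimate, this mass is $\preceq|\omega-\omega_0|/\varepsilon_\pm$.

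If $\int D^2|d\mu|\le\Lambda^{-C}$ with $C$ large, the integral can be absorbed in the norm $\sup|X|/D$. The boundary problem then has trivial kernel, and its Green's function is holomorphic in $\omega$ and satisfies \eqref{eq:G1}. If $G_0$ satisfies \eqref{eq:G2}, we use the norm $\sup e^{\gamma|s-s'|}|X(s)|$ instead. In that case $\int|d\mu|\le\Lambda^{-C}$ suffices, and \eqref{eq:G2} is preserved.

Put $\widetilde G=e^{-i\omega|r_*(s)|}G$. For $s'\in\K$ and $s$ beyond $s_\pm$, we have
\begin{equation}\label{eq:beyond}
\widetilde G(s,s')=\mathsf m(s,\omega)\widetilde G(s_\pm,s').
\end{equation}
Up to a unimodular factor independent of $\omega$, the vector $\mathsf mf$ equals $\sU(s)f_1/\sU_1(s_+)$ or $\sV(s)f_2/\sV_2(s_-)$. So $\mathsf m$ is bounded and holomorphic in the discs of Lemma~\ref{lem:jost}.

\begin{lemma}\label{lem:symbol}
Let $s'\in\K$, let $s$ be arbitrary, and let $j\ge0$. At distance at least $\delta/2$ from the thresholds, $|\partial_\omega^j\widetilde G|\preceq1$. For $0<|\xi|\le\delta$ and $\rho=\rho_c(s)$,
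\begin{align}
|\xi^j\partial_\omega^j\widetilde G|&\preceq\log\big(2+\min(\rho,|\xi\rho|^{-1})\big),\label{eq:S1}\\
|\xi^j\partial_\omega^j\widetilde G|&\preceq(|\xi|+\rho^{-1})^\gamma\qquad\text{if }\nu_c\ge\gamma>0.\label{eq:S2}
\end{align}
\end{lemma}

\begin{proof}
Let $\varepsilon=\min(\varepsilon_+,\varepsilon_-)$. On $I$ we have $|\partial_\omega B|\preceq x+x^{-1}\preceq e^{-D}/\varepsilon$ and $|r_*|\preceq1/\varepsilon$. Apply the perturbation principle on $I$ with true conditions. It extends Proposition~\ref{prop:green} to discs of radius $\Lambda^{-C}\varepsilon$, on which $e^{-i\omega|r_*|}$ is bounded for $s\in I$. By \eqref{eq:beyond} and Cauchy's estimate, it remains to evaluate the right sides of \eqref{eq:G1} and \eqref{eq:G2}.

Away from the thresholds, $|I|=O(\log\Lambda)$. Near a threshold, up to errors $O(\log\Lambda)$, a point of $I$ is at distance $\log\rho$ from $\K$, a long endpoint is at distance $\log|\xi|^{-1}$, and a short endpoint is at distance zero. This gives \eqref{eq:S2}. It also gives \eqref{eq:S1} when there is a short end. When both ends are long, \eqref{eq:S1} follows from \eqref{eq:two} and \eqref{eq:S2}.
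\end{proof}

\section{Late-time asymptotics and proof of Theorems~\ref{thm:main} and~\ref{thm:tails}}\label{sec:asymp}

\subsection{Upper bounds}
Let $g(\omega,s')$ be smooth and supported in $\{|\xi|\le\delta\}\times\K$, and define
\[
X_g(t,s)=\frac1{2\pi}\iint e^{-i\omega t}G(s,s')g\,ds'\,d\omega=\frac1{2\pi}\iint e^{-i\omega\tau}\widetilde G(s,s')g\,ds'\,d\omega .
\]
Fix $\chi\in C_c^\infty((-1,1))$ equal to $1$ on $[-\frac12,\frac12]$, and put $\chi_h=\chi(\xi/h)$.

\begin{proposition}\label{prop:upper}
Let $0\le\gamma\le\Re\nu_c$ and $l\in\{0,1\}$. For some $N=N(\gamma)$ and all $\tau\in\reals$,
\[
|X_{\xi^lg}|\preceq\|g\|_{C^N}\langle\tau\rangle^{-l}w_\gamma(\langle\tau\rangle,\rho_c).
\]
\end{proposition}

\begin{proof}
We write $\tau$ for $\langle\tau\rangle$ and $\rho$ for $\rho_c$. Suppose that an amplitude is supported in $|\xi|\le h\le1$ and that its $j$th derivative is $\preceq\alpha h^{-j}$ for $j\le N$. Integration by parts shows that it contributes
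\begin{equation}\label{eq:bump}
\preceq\alpha h^{1+l}(1+h\tau)^{-N}.
\end{equation}
Decompose $\xi$ dyadically and sum \eqref{eq:bump}. By Lemma~\ref{lem:symbol}, this proves the proposition when $\gamma=0$ or $\rho\ge\tau$.

Now let $\gamma>0$ and $\rho<\tau$. Put $h_0=\Lambda^{-C_2}/\rho$, where $C_2\gg C_1\gg1$. By \eqref{eq:S2}, the contribution of $(1-\chi_{h_0})\widetilde G$ is
\begin{equation}\label{eq:high}
\preceq\rho^{-1-l-\gamma}(\rho/\tau)^N\le\rho^\gamma\tau^{-1-l-2\gamma},
\end{equation}
as required.

At lower frequencies we approximate $G$ by functions that are holomorphic across the threshold. For $h=2^{-j}h_0$, let $I_h$ be $I(\omega_c+h)$ with each long end cut off at $\rho_c=\Lambda^{-C_1}/h$. Let $G^h$ be the Green's function on $I_h$ with the true condition at a short end and the condition frozen at $\omega_0=\omega_c+h$ at each long end. For complex $|\xi|\le4h$ we have $\int|d\mu|\preceq\Lambda^{-C_1}$. So $G^h$ is holomorphic in this whole disc and satisfies \eqref{eq:G2}.

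Let $G^\flat$ be $G$ or $G^{h/2}$. Formula \eqref{eq:greenid}, with $G_0=G^h$, expresses $(G^\flat-G^h)(s,s')$ as a sum of terms $\pm G^h(s,s_e)G^\flat(s_e,s')$ over the long endpoints $s_e$ of $I_h$. Therefore
\begin{equation}\label{eq:diff}
|(G^\flat-G^h)(s,s')|\preceq(\rho h)^\gamma h^\gamma,\qquad s'\in\K .
\end{equation}
For $G^{h/2}$ this holds in $|\xi|\le2h$. For $G$ it holds in discs of radius $\Lambda^{-C}h$ about the real points $h/4\le|\xi|\le h$. The factor $e^{-i\omega|r_*|}$ is bounded in these discs, and \eqref{eq:beyond} covers points $s$ beyond a short endpoint. For $\xi\neq0$,
\[
\chi_{h_0}G=\chi_{h_0}G^{h_0}+\sum_{h\le h_0}\Big[(\chi_h-\chi_{h/2})(G-G^h)+\chi_{h/2}(G^{h/2}-G^h)\Big].
\]
The first term contributes at most \eqref{eq:high}. By \eqref{eq:diff}, Cauchy's estimate and \eqref{eq:bump}, the sum contributes
\[
\preceq\rho^\gamma\sum_hh^{1+l+2\gamma}(1+h\tau)^{-N}\lesssim\rho^\gamma\tau^{-1-l-2\gamma}.\qedhere
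\]
\end{proof}

We now construct the decomposition in Theorem~\ref{thm:tails}. Let $H(t)$ be smooth, with $H=0$ for $t\le0$ and $H=1$ for $t\ge1$. Then $H\psi$ solves \eqref{eq:dirac} with the smooth, compactly supported source $H'\mathsf N\psi$. Put
\[
F=\Delta^{-1/2}\sigma_3\int e^{i\omega t}H'\mathsf N\psi\,dt,
\]
and let $F_{m\kappa}(\omega,s)\in\mathbb C^2$ be its coefficients in the two bases of Lemma~\ref{lem:ang}. They are supported in $s\in\K$. All their derivatives are $O(\Lambda^{-\infty})$, by Lemma~\ref{lem:ang} and integration by parts in $t$ and with $A(\omega)$. Define
\begin{equation}\label{eq:rep}
\psi^\sharp=\sum_{m,\kappa}\frac{e^{im\varphi}}{2\pi}\iint e^{-i\omega t}\begin{pmatrix}S_1&0\\0&S_2\end{pmatrix}G(s,s')F_{m\kappa}(\omega,s')\,ds'\,d\omega .
\end{equation}
Let $\psi_c$ be the $(m,\kappa)$ term with the factor $\chi((\omega-\omega_c)/\delta)$ inserted. Proposition~\ref{prop:upper}, applied with $g=S_i\chi_\delta F_{m\kappa}$, gives \eqref{eq:channelbound}. By Lemma~\ref{lem:symbol}, $\psi^\sharp-\sum\psi_c=O(\langle\tau\rangle^{-\infty})$.

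The function $\psi^\sharp$ is smooth and solves the same equation as $H\psi$. Our bounds hold for both signs of $\tau$ and give $|\psi^\sharp|\lesssim\langle\tau\rangle^{-3/4}$. The conserved norm is equivalent to that of $L^2(dr_*\,d\Omega)$, so $\|\psi^\sharp(t)\|\to0$ as $t\to-\infty$. The energy inequality now shows that $\psi^\sharp=H\psi$.

Summing \eqref{eq:channelbound} gives \eqref{eq:main}. For a channel with two long ends we take $\gamma=\max(\gamma_\scri,\gamma_\hor)$ and use $w_\gamma\lesssim w_{\gamma'}$ for $\gamma\ge\gamma'$. The radiation fields exist by Lemma~\ref{lem:jost} and dominated convergence in \eqref{eq:rep}, and \eqref{eq:rates} follows.

We record one refinement. When $\varepsilon_-\ge\delta/2$, we have $\Delta^{-1/2}\preceq1$ on $I$, and the first row of $\mathsf m$ is $\preceq\sqrt\Delta$ for $s\le s_-$. So the first component of the remainder, and that of each $\psi_c$ for which $\hor$ is short, obeys the same bounds after division by $\sqrt\Delta$.

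\subsection{Leading terms}
Fix a channel and write $\nu,\beta,\lambda$ for $\nu_c,\beta_c,\lambda_c$. Constants may now depend on $c$. We describe a long end as though it were $\scri$. For $\hor$ we first apply \eqref{eq:refl}, which also changes the sign of the source. Put $z=x$ at $\scri$ and $z=(M^2+a^2)/x$ at $\hor$. Towards the long end,
\begin{equation}\label{eq:z}
|r_*|=z+O(\log z),\qquad B=i\xi z\sigma_3+B_c+O(|\xi|+z^{-1}).
\end{equation}
The model is therefore the radial Dirac--Coulomb equation
\begin{equation}\label{eq:model}
z\partial_zX=(i\xi z\sigma_3+B_c)X .
\end{equation}
The vectors $v_\pm=(\lambda,\pm\nu-i\beta)$ satisfy $B_cv_\pm=\pm\nu v_\pm$. If $\nu=0$, then $v_0=(0,1)$ satisfies $B_cv_0=v_+$. Set
\[
\Psi(\tau,z)=\sT(\tau,z)z^\nu v_+,\qquad C_\nu=2\lambda\nu K_c\quad(\nu\ne0),\qquad C_\nu=-1\quad(\nu=0).
\]
Appendix~\ref{app:model} constructs an outgoing solution $U^0(\xi,z)$ of \eqref{eq:model}, equal to $z^{-\nu}$ times a function of $\xi z$, such that
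\begin{equation}\label{eq:FT}
\frac1{2\pi}\int e^{-i\xi\tau}e^{-i\xi z}U^0\,d\xi=C_\nu\Psi(\tau,z),\qquad\tau>0.
\end{equation}
As $\xi z\to0$, it satisfies
\begin{equation}\label{eq:small}
U^0=\begin{cases}
z^{-\nu}(v_-+o(1)),&\nu>0,\\
z^{B_c}(v_-+\zeta v_+)+O(|\xi z|),&\nu^2<0,\\
z^{B_c}\big(v_0+(\log(-i\xi)+c_0)v_+\big)+O(|\xi z\log|\xi z||),&\nu=0,
\end{cases}
\end{equation}
where $\zeta=\zeta_0(-i\xi)^{2\nu}$, $\zeta_0=C_\nu\Gamma(-2\nu)$, and $c_0$ is a constant.

In the variable $|\xi|z$, the integral equations \eqref{eq:volt} differ from those of the model by $O(|\xi|)$. Also $\Phi-\xi|r_*|=\beta\log z+\mathrm{const}+O(z^{-1})$. So we may multiply $U$ by a function of $\xi$ to arrange that, for each $\epsilon>0$,
\begin{equation}\label{eq:compare}
e^{-i\xi|r_*|}U=e^{-i\xi z}U^0+O_\epsilon\big(|\xi|^{\Re\nu+3/4}\big),\qquad|\xi|z\ge\epsilon .
\end{equation}
Between $|\xi|z=\epsilon$ and $s_+$, this follows from \eqref{eq:z} and Gronwall's inequality.

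At $\omega=\omega_c$, a long end is a regular singular point of \eqref{eq:ode}. If $\nu>0$, there are solutions $z^{\pm\nu}(v_\pm+o(1))$. If $\nu^2\le0$, there is a fundamental matrix $\mathsf E=(1+O(z^{-1}))z^{B_c}$. Suppose that the other end is short, and let $Y$ be the multiple of $V(\cdot,\omega_c)$ of the form
\[
Y=z^\nu(v_++o(1)),\qquad Y=\mathsf E(v_++\alpha v_-),\qquad Y=\mathsf E(v_0+\alpha v_+)
\]
in the cases $\nu>0$, $\nu^2<0$ and $\nu=0$ respectively. This normalization is possible because $J(V)<0$. Indeed, the decaying solution in the first case and $\mathsf Ev_+$ in the third have zero flux. In the second case, our choice of root gives $J(v_+)<0<J(v_-)$. If both ends are long, then $B(s,\omega_c)=B_c$ and we take $Y=z^\nu v_+$.

After undoing \eqref{eq:refl} if necessary, define
\begin{equation}\label{eq:phi}
\phi_c=e^{im\varphi}(Y_1S_1,Y_2S_2),\qquad\phi_c^*=e^{im\varphi}(\overline Y_2S_1,\overline Y_1S_2),\qquad S=S(\omega_c).
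\end{equation}
Both give solutions of frequency $\omega_c$, since $\sigma_1\overline B\sigma_1=B$.

\begin{proposition}\label{prop:lead}
Let $b=K_c\int\det(g(\omega_c,s),Y(s))\,ds$. The asymptotic formulas of Theorem~\ref{thm:tails} hold with $X_g,Y,b$ in place of $\psi_c,\phi_c,b_c$. Moreover, at a long end and uniformly in $z\ge\epsilon\tau$,
\begin{equation}\label{eq:wave}
e^{i\omega_ct}X_g=\begin{cases}
b\Psi+o(\tau^{-1-\nu}),&\nu>0,\\
b\big(\Psi+\sum_{j\ge1}\Psi_j\big)+o(\tau^{-1}),&\nu^2<0,\\
(b\Psi+o(\tau^{-1}))/\log\tau,&\nu=0.
\end{cases}
\end{equation}
Here $\Psi_j(\tau,z)$ is homogeneous of degree $-1-(2j+1)\nu$, and the series converges geometrically.
\end{proposition}

\begin{proof}
We use the following form of dominated convergence. Suppose that functions $f_\tau(u)$ tend to zero locally uniformly in $u\ne0$, and that $|u^j\partial_u^jf_\tau|\le C_j(|u|^{-1/2}+|u|^{C})$ for all $j$. Then the oscillatory integral $\int e^{-iu}f_\tau\,du$ tends to zero. This follows by dyadic decomposition and integration by parts. We apply it with $u=\xi\tau$.

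By Proposition~\ref{prop:upper} with $l=1$, a smooth function of $\omega$ in the amplitude may be replaced by its value at $\omega_c$. In particular, \eqref{eq:beyond} carries the asymptotics at a short endpoint uniformly to all points beyond it. We ignore those points from now on.

\emph{The case $\nu>0$, with $z\ge\epsilon\tau$.} Let $G_c$ be the Green's function at $\omega_c$ that decays at each long end and satisfies the true condition at a short end. It exists because $Y$ grows, and it is $O(e^{-\nu|s-s'|})$. By \eqref{eq:G2} with $\gamma=\nu$, every limit of $G$ as $\xi\to0$ has these properties. So $G\to G_c$ locally uniformly.

Let $X=G(\cdot,s')f$ with $s'\in\K$. For $s'<s\le s_+$,
\[
\det(X,Y)'=\det\big((B(s,\omega)-B(s,\omega_c))X,Y\big)=O(|\xi|z).
\]
Hence $\det(X,Y)=\det(f,Y(s'))+o(1)+O(|\xi|z)$. On the other hand, $X$ is a multiple of $U$ there, and the coefficient is bounded by \eqref{eq:G2} and \eqref{eq:compare}. Let $\xi\to0$ with $|\xi|z$ fixed, and then let $|\xi|z\to0$. By \eqref{eq:small} and $\det(v_-,v_+)=2\lambda\nu$, the coefficient tends to $\det(f,Y(s'))/2\lambda\nu$. Now \eqref{eq:wave} follows from \eqref{eq:compare}, \eqref{eq:FT} and dominated convergence, with \eqref{eq:S2} as the majorant. This also proves (i) in the present region.

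\emph{The case $\nu>0$, in the remaining region.} Apply \eqref{eq:greenid}, with $G_0=G_c$, to $\int G(s,s')g(\omega,s')\,ds'$. Cut off each long end at $z=\epsilon t$, and use the endpoint of $I$ at a short end. Then take the inverse Fourier transform at time $t$.

The term $\int G_cg$ contributes $O(t^{-\infty})$. The term at a short endpoint contains a factor $\xi$, so it contributes $O(t^{-2-2\nu})$. The difference
\[
B(s,\omega)-B(s,\omega_c)=i\xi\,\frac{r^2+a^2}{\sqrt\Delta}\,\sigma_3+(\lambda_{m\kappa}(\omega)-\lambda)\sigma_1
\]
also contains this factor. By Proposition~\ref{prop:upper}, its contribution is at most
\[
C\int e^{-\nu|s-s''|}\rho_c(s'')^{1+\nu}t^{-2-2\nu}\,ds''\lesssim\epsilon\,\rho_c(s)^\nu t^{-1-2\nu}.
\]
At the long endpoint $s_2$, \eqref{eq:wave} gives
\[
e^{i\omega_ct}X_g(t,s_2)=t^{-1-2\nu}\big(bY(s_2)+(\epsilon t)^\nu(O(\epsilon)+o(1))\big),
\]
and $-G_c(s,s_2)Y(s_2)=Y(s)$. Thus
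\[
e^{i\omega_ct}X_g(t,s)=t^{-1-2\nu}\big(bY(s)+\rho_c^\nu(O(\epsilon)+o(1))\big),
\]
with one term $bY$ for each long end. In this region $\sT=t^{-1-2\nu}(1+O(\epsilon)+o(1))$. Letting $\epsilon\to0$ proves (i).

\emph{The cases $\nu^2\le0$.} By \eqref{eq:two}, there is one long end. On $I$, the coefficient matrices of \eqref{eq:ode} at $\omega$ and at $\omega_c$, and that of \eqref{eq:model}, all equal $B_c+O(e^{-D})$. Also $e^{sB_c}=O(1+|s|)$. Gronwall's inequality, applied from each endpoint to the midpoint, bounds the transfer matrices by a power of $\log|\xi|^{-1}$. Their inverses obey the same bound, since the determinants equal one.

We compare $U$ with $U^0$ for $z\ge|\xi|^{-1/2}$, and with a solution at $\omega_c$ for $z\le|\xi|^{-1/2}$. In each region, the integral of the difference of the coefficients is $O(|\xi|^{1/2})$. Write the main term of \eqref{eq:small} as $z^{B_c}v(\xi)$. It follows that, with errors $O(|\xi|^{1/3})$,
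\[
e^{-i\xi|r_*|}U=e^{-i\xi z}U^0\quad(z\ge|\xi|^{-1/2}),\qquad U=\mathsf Ev(\xi)\quad(z\text{ bounded}).
\]
A constant multiple of $V$ equals $Y+O(\xi)$ for bounded $z$. The Wronskian is then $W^0+O(|\xi|^{1/3})$, where
\[
W^0=2\lambda\nu(1-\alpha\zeta)\quad(\nu^2<0),\qquad W^0=\lambda\big(\log(-i\xi)+c_0-\alpha\big)\quad(\nu=0).
\]
If $\nu^2<0$, the signs of the fluxes of $U^0$ and $Y$ give
\[
J(v_-)+|\zeta|^2J(v_+)>0>J(v_+)+|\alpha|^2J(v_-).
\]
Hence $|\alpha\zeta|<1$ for both signs of $\xi$; that is, $|\alpha\zeta_0|e^{\pi|\nu|}<1$. In both cases $W^0$ is bounded away from zero for small $\xi$.

Substitution in \eqref{eq:G} gives, again with errors $O(|\xi|^{1/3})$,
\begin{align}
e^{-i\xi|r_*|}Gf&=e^{-i\xi z}U^0\det(f,Y(s'))/W^0&&(z\ge|\xi|^{-1/2}),\label{eq:far}\\
Gf&=G_cf+\zeta\,Y(s)\det(f,Y(s'))/W^0&&(z\text{ bounded}).\label{eq:near}
\end{align}
Here $G_c$ is independent of $\xi$, and $\zeta$ is to be replaced by $1$ if $\nu=0$. By \eqref{eq:S1}, the errors contribute at most
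\[
C\sum_hh\min\big(h^{1/3},(h\tau)^{-N}\log(2/h)\big)=O(\tau^{-5/4}).
\]
When $z\ge\epsilon\tau$, the frequencies $|\xi|\le(\epsilon\tau)^{-2}$ not covered by \eqref{eq:far} contribute less than this.

The inverse Fourier transform of $(-i\xi)^\sigma$ is $\tau^{-1-\sigma}/\Gamma(-\sigma)$ for $\tau>0$. If $\nu^2<0$, expand $(1-\alpha\zeta)^{-1}$ in a geometric series. Then \eqref{eq:far} and \eqref{eq:FT} give \eqref{eq:wave}, and \eqref{eq:near} gives (ii) with
\begin{equation}\label{eq:P}
P_c(\log\tau)=\sum_{j\ge0}\frac{\Gamma(-2\nu)}{\Gamma(-2(j+1)\nu)}\big(\alpha\zeta_0\tau^{-2\nu}\big)^j .
\end{equation}
The series converges because $|\alpha\zeta_0|e^{\pi|\nu|}<1$.

If $\nu=0$, then $K_c=1/\lambda$. With $\xi=u/\tau$,
\[
\frac\lambda{W^0}=-\frac1{\log\tau}-\frac{\log(-iu)+c_0-\alpha+o(1)}{(\log\tau)^2}.
\]
For small $\xi$, the last numerator and its derivatives under $u\partial_u$ are $O(1+\log^2|u|)$. For $\tau>0$, a constant has inverse transform $0$ and $\log(-i\xi)$ has inverse transform $-1/\tau$. Dominated convergence now gives (iii) and \eqref{eq:wave}.
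\end{proof}

To finish the proof of Theorem~\ref{thm:tails}, replace $S(\omega)$ by $S(\omega_c)$ in $\psi_c$ and apply Proposition~\ref{prop:lead} with $g=\chi_\delta F_{m\kappa}$. Conservation of the inner product gives
\[
\int\det(F_{m\kappa}(\omega_c,s),Y(s))\,ds=\int H'(t)\,\langle\psi(t),e^{-i\omega_ct}\phi_c^*\rangle\,dt=\langle\psi_0,\phi_c^*\rangle .
\]
This is the stated formula for $b_c$.

\subsection{Sharpness}
We first prove the assertions about $\gamma_\hor$, for $d=0$. If $a=0$, the channels with long end $\hor$ have $\beta_c=Z$ and $\lambda_c=\kappa$. So $\gamma_\hor<1$ for $Z\ne0$. If $a\ne0$, choose $m=\pm\frac12$ with $amZ\ge0$. Then $am\omega_m>0$, and Appendix~\ref{app:ang} shows that $\lambda_{m1}(\omega_m)<1$. Again $\gamma_\hor<1$.

Next, test $A(\omega_m)$ on a fixed spinor supported in $|\theta-\pi/2|<\epsilon$. Let $|m|\to\infty$ and then $\epsilon\to0$. For $\kappa=|m|+\frac12$ this gives
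\[
\limsup_{|m|\to\infty}\frac{\lambda_c}{|m|}\le\frac{M^2}{M^2+a^2},\qquad\text{whereas}\qquad\frac{|\beta_c|}{|m|}\to\frac{2M|a|}{M^2+a^2}.
\]
If $|a|>M/2$, it follows that $\nu_c^2<0$ for all large $|m|$, and $\gamma_\hor=0$.

We now rule out cancellation between channels. Let $c$ be a channel with $\kappa=|m|+\frac12$ and $K_c\ne0$. Its coefficient $b_c$ is nonzero for data outside a closed hyperplane, or two hyperplanes if both ends are long. Convolve $H\psi$ in $t$ with a Schwartz function whose Fourier transform is $\chi_{\delta/2}$. Then pair the $i$th component with $e^{im\varphi}S_i(\omega_c)$.

The speed of propagation in $r_*$ is at most $1+O(\Delta/r^4)$, so $\tau$ is bounded below on the support of $H\psi$. These operations therefore preserve bounds $O(\tau^{-\sigma})$ and $o(\tau^{-\sigma})$, both on compact sets and for the radiation fields. They remove all channels except those with the same $m$ and $\omega_c$. The channels among these with larger $\kappa$ have $\Re\nu\ge\Re\nu_c$, and orthogonality at $\omega_c$ gives them a factor $\xi$. By Proposition~\ref{prop:upper}, their sum is $O(\tau^{-1}w_{\Re\nu_c})$. The result thus has the asymptotics of Proposition~\ref{prop:lead}, with $b\neq0$.

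These leading terms do not vanish. The solution $Y$ is nowhere zero, and $|Y|$ has a nonzero limit at a short end. If both ends are long, the two solutions $Y$ are linearly independent. At a long end,
\[
z^{-i\beta}\Psi\to2^{-\nu+i\beta}\lambda\,\tau^{-1-\nu-i\beta}(1,0)\qquad(z\to\infty).
\]
If $\nu^2<0$, averaging over a period in $\log\tau$ isolates the term $j=0$. So the decay is no faster than $\tau^{-1-2\Re\nu_c}$ on compact sets and at a short end, and no faster than $\tau^{-1-\Re\nu_c}$ at a long end. If $\nu_c=0$, this holds up to the logarithms in (iii) and \eqref{eq:wave}.

If $Z\ne0$, apply this to the channel $(\frac12,1,0)$. If $d=0$ and $(a,Z)\ne(0,0)$, apply it also to a sequence of channels with long end $\hor$, $\kappa=|m|+\frac12$ and $1>\Re\nu_c\to\gamma_\hor$. All these channels have $K_c\ne0$. This completes the proof of Theorem~\ref{thm:main}. It also shows that $O$ cannot be replaced by $o$ in \eqref{eq:rates} when the exponent is attained by such a channel with $\nu_c\ne0$.

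\begin{proof}[Proof of Corollary~\ref{cor:inst}]
Take one of the horizon channels just used. Let $\eta_c(\tau,r)$ be the pairing of $\eta$ with $e^{im(\varphi+\varphi_*)}S_1(\omega_c)$. We work where
\[
u=\frac\tau z=\frac{\tau(r-M)}{M^2+a^2}\in[1,2].
\]
There the other channels contribute $O(\tau^{-1})$ to $\eta_c$. For those with the same threshold, this follows from orthogonality as above. For the rest, it follows from the refinement recorded after \eqref{eq:rep}.

The change of gauge and coordinates multiplies $e^{i\omega_ct}X_g$ by $e^{-i\omega_c\tau}e^{i\Phi}$, with $\Phi$ evaluated at $\omega_c$. Here $e^{i\Phi}$ is asymptotic to a constant multiple of $z^{-i\beta}$. If $\nu>0$, the second component of \eqref{eq:wave} therefore gives
\[
e^{i\omega_c\tau}\tau^{\nu+i\beta}\eta_c\to b'(2+u)^{-1-\nu+i\beta},\qquad b'\ne0,
\]
uniformly in $u$. The same holds after averaging over a period in $\log\tau$ if $\nu^2<0$, and after multiplication by $\log\tau$ if $\nu=0$.

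The limit is not a polynomial, so it has a nonzero finite difference of every order $j$. Since $\partial_r=\tau(M^2+a^2)^{-1}\partial_u$, it follows that $\sup|\partial_r^j\eta|\gtrsim\tau^{j-\Re\nu}$ along a sequence of times, with an extra factor $1/\log\tau$ if $\nu=0$. Now let $\Re\nu$ approach $\gamma_\hor$. If $|a|>M/2$, use a channel with $\nu^2<0$.
\end{proof}

\appendix

\section{Angular estimates}\label{app:ang}

\begin{proof}[Proof of Lemma~\ref{lem:ang}]
The operator $A(0)$ is the Dirac operator of $\sphere^2$, with eigenvalues $\pm\kappa$, and $A(\omega)=A(0)+a\omega\sin\theta\,\sigma_1$. For an eigenfunction $S$, the function $u=\sqrt{\sin\theta}\,S$ vanishes at both poles and solves
\begin{equation}\label{eq:angode}
u_1'=qu_1+\lambda u_2,\qquad u_2'=-qu_2-\lambda u_1,\qquad{}'=\partial_\theta .
\end{equation}
Two such solutions have zero Wronskian, so the eigenvalues are simple. They are nonzero because each of $\exp(\pm\int q)$ is unbounded at one pole. The min-max principle gives $|\lambda_{m\kappa}-\kappa|\le|a\omega|$. The assertion about bases holds because $A$ anticommutes with $\sigma_3$.

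The involution $u(\theta)\mapsto\sigma_1u(\pi-\theta)$ commutes with every $A(\omega)$. We claim that $\lambda=\lambda_{m\kappa}$ is at distance at least $\Lambda^{-C}$ from the other eigenvalues of the same parity. Analytic perturbation theory in that parity class, together with elliptic regularity, then gives the rest of the lemma.

Let $\lambda'$ be another such eigenvalue, with $h=|\lambda-\lambda'|\le1$. Take real eigenfunctions $v,\tilde v$ of \eqref{eq:angode} for $\lambda,\lambda'$ that are orthonormal in $L^2(0,\pi/2)$. Since $\det(v,\tilde v)'=(\lambda-\lambda')\,v\cdot\tilde v$, we have $|\det(v,\tilde v)|\le h$.

The function $q^2$ is convex in $\sin\theta$. So the set where $|q|\le\lambda$ in $(0,\pi/2]$ is an interval $[\theta_1,\theta_2]$; if it is empty, put $\theta_1=\theta_2=\pi/2$. By the bound on the determinant, some real linear combination $u$ of $v$ and $\tilde v$ has norm one and satisfies $|u(\theta_1)|^2\le h$. It solves \eqref{eq:angode} with an error of $L^2$ norm at most $h$. Put $R_1=u_1^2-u_2^2$ and $R_2=2u_1u_2$. Up to errors $O(h)$ in $L^1$,
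\[
(|u|^2)'=2qR_1,\qquad R_1'=2q|u|^2+2\lambda R_2,\qquad R_2'=-2\lambda R_1 .
\]
Also $R_1(0)=0$, and $R_1(\pi/2)=0$ by parity.

Outside $[\theta_1,\theta_2]$, the main term of $R_1'$ has the sign of $q$. Hence $\sgn(q)R_1\ge-Ch$ on $(0,\theta_1)$ and $\sgn(q)R_1\le Ch$ on $(\theta_2,\pi/2)$. Integrating the first identity gives
\[
|u(\theta)|^2\le\max_{[\theta_1,\theta_2]}|u|^2+C\Lambda h(1+|\log\theta|).
\]

On $[\theta_1,\theta_2]$, consider an exact solution of \eqref{eq:angode} and put $E=(1+\Lambda^{-2})|u|^2+qR_2/\lambda$. Then $E\ge|R_1|/\Lambda$ and $E\ge(1+\Lambda^{-2}-|q|/\lambda)|u|^2$. Since $E'=2\Lambda^{-2}qR_1+q'R_2/\lambda$, we get
\[
\frac{|E'|}E\le\frac{2\lambda}\Lambda+\frac{|q'|/\lambda}{1+\Lambda^{-2}-|q|/\lambda}.
\]
The function $|q|$ has at most two monotone pieces, so the right side has integral $O(\log\Lambda)$. The transfer matrices on $[\theta_1,\theta_2]$ are therefore $\preceq1$. By Duhamel's formula, our combination satisfies $|u|^2\preceq h$ there. Hence $1=\int|u|^2\preceq h$, which proves the claim.
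\end{proof}

We also used that $\lambda_{m1}(\omega)<1$ when $|m|=\frac12$ and $am\omega>0$. By the symmetry $q\mapsto-q$, we may take $m=\frac12$. The operator with kernel $\mathbf 1_{\theta'<\theta}\exp(-\int_{\theta'}^\theta q)$ maps $u_1$ to $-u_2/\lambda$ for every eigenfunction. It is therefore compact, with norm $1/\lambda_{m1}$. Its kernel is nonnegative and strictly increasing in $a\omega$ on $\theta'<\theta$. So its norm is strictly increasing in $a\omega$, and it equals $1$ at $a\omega=0$.

\section{Model calculation}\label{app:model}

In the time domain, \eqref{eq:model} reads
\[
z(\partial_z+\partial_t)X_1=i\beta X_1+\lambda X_2,\qquad z(\partial_z-\partial_t)X_2=-i\beta X_2+\lambda X_1 .
\]
Put $\mu_\pm=\nu\pm i\beta$, so that $\mu_+\mu_-=\lambda^2$. With $\tau=t-z$, direct substitution shows that
\[
\Psi=z^\nu(t-z)^{-\mu_+}(t+z)^{-\mu_-}\Big(\frac\lambda{t-z},\ \frac{\mu_-}{t+z}\Big)
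\]
is a solution for $\tau>0$. When $\Re\mu_+$ is very negative, its extension by zero is a solution everywhere. By analytic continuation in the parameters, $\Psi/\Gamma(-\mu_+)$ always defines a distributional solution supported in $\tau\ge0$.

Let $\mathbf U$ be Tricomi's function. By its Laplace integral \cite[13.4.4]{DLMF}, the Fourier transform in $t$ of this distribution is
\[
\mathcal U=(4z)^{-\nu}e^{i\xi z}\begin{pmatrix}\lambda\,\mathbf U(-\mu_+,1-2\nu,-2i\xi z)\\-\lambda^2\,\mathbf U(1-\mu_+,1-2\nu,-2i\xi z)\end{pmatrix}.
\]
As $\mathbf U(a',b',\varsigma)\sim\varsigma^{-a'}$ for large $\varsigma$, this is a nonzero outgoing solution of \eqref{eq:model}. Define
\[
U^0=\frac{4^\nu\Gamma(\mu_-)}{\Gamma(2\nu)}\,\mathcal U\quad(\nu\ne0),\qquad U^0=-\Gamma(\mu_-)\,\mathcal U\quad(\nu=0).
\]
Then \eqref{eq:FT} holds.

It remains to check \eqref{eq:small}. We use the behavior of $\mathbf U$ as $\varsigma\to0$ \cite[13.2(iii)]{DLMF}. If $\nu^2<0$,
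\[
\mathbf U(a',1-2\nu,\varsigma)=\frac{\Gamma(2\nu)}{\Gamma(a'+2\nu)}+\frac{\Gamma(-2\nu)}{\Gamma(a')}\varsigma^{2\nu}+O(\varsigma).
\]
If $\nu>0$, the left side tends to the first term on the right. If $\nu=0$,
\[
\mathbf U(a',1,\varsigma)=-\frac1{\Gamma(a')}\Big(\log\varsigma+\frac{\Gamma'(a')}{\Gamma(a')}-2\Gamma'(1)\Big)+O(\varsigma\log\varsigma).
\]
Taking $a'=-\mu_+$ and $a'=1-\mu_+$, and using $\mu_+\mu_-=\lambda^2$, gives the three lines of \eqref{eq:small}.

\end{document}
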